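\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathscr{H}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Sig}{\mathscr{S}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\hor}{{\mathrm{hor}}}
\newcommand{\ext}{{\mathrm{ext}}}
\newcommand{\Un}{{\mathrm{U}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bra}{\mathopen{<}}
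\newcommand{\ket}{\mathclose{>}}
\newcommand{\Sl}{\mathopen{\prec}}
\newcommand{\Sr}{\mathclose{\succ}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}

\title[The Unruh State for Massive Dirac Fields]{The Unruh State and the Hawking Effect for Massive Dirac Fields in the Kerr-Newman Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantized Dirac field of positive mass and arbitrary charge is studied in the non-extreme Kerr-Newman geometry. It is proved that the Unruh state is a Hadamard state outside, on and inside the event horizon, and that it is the only stationary Hadamard state without particles incoming from infinity. In asymptotically flat space-times which settle down to a Kerr-Newman black hole, at no prescribed rate, every Hadamard state without incoming particles is shown to converge to the Unruh state. The renormalized fluxes of charge, energy and angular momentum in the Unruh state are shown to be given by the Hawking-Page formulas. As an application, no generalized fermionic projector state of the exterior Schwarzschild geometry has a Hadamard extension across the event horizon.
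\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The fermionic signature operator~$\Sig_m$ was used by Finster and R\"oken~\cite{FR} to single out a family of states of the massive Dirac field in the exterior Schwarzschild geometry (see~\cite{FK} for the Reissner-Nordstr\"om geometry). They ask which of these states are Hadamard states and what they mean physically. Behind this lies a more basic question: in which state is the Dirac field after a black hole has formed? We answer this question for particles of any mass~$m>0$ and any charge~$e$, and for all Kerr-Newman black holes with~$a^2+Q^2<M^2$.

The expected answer goes back to Hawking~\cite{Haw} and Unruh~\cite{Un}. Followed to the past, a Dirac wave splits into a part which comes from the horizon and a part which comes from infinity, so that the solution space decomposes as
\[ \H = \H_\hor \oplus \H_\infty \:. \]
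The {\em{Unruh state}} is obtained by occupying those waves in~$\H_\hor$ which have negative frequency in the affine parameter of the horizon, and those waves in~$\H_\infty$ which have negative energy. In the exterior region its one-particle density operator is
\begin{equation} \label{Cext}
C_\ext = f_\kappa\big(H-\Omega J - e \Phi\big)\, P + 1_{(-\infty,0)}(H)\,(1-P) \:,\qquad f_\kappa(\omega) := \frac{1}{1+e^{2 \pi \omega/\kappa}} \:.
\end{equation}
Here~$H$ and~$J$ are the energy and the angular momentum, $P$ projects onto the waves from the horizon, and~$\kappa$, $\Omega$ and~$\Phi$ are the surface gravity, the angular velocity and the electric potential of the horizon. To justify this answer, one must show that the Unruh state satisfies the Hadamard condition, on which the renormalization of currents and of the energy-momentum tensor rests. One must also show that it is reached in gravitational collapse.

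We first recall what is known. The Hadamard property of the Unruh state was proved for the wave equation in the Schwarzschild geometry in~\cite{DMP}, and for scalar fields on black holes with a positive cosmological constant in~\cite{HWZ, Kl}. In the Kerr geometry it was proved for massless fermions by G\'erard, H\"afner and Wrochna~\cite{GHW} for small~$a$ and by H\"afner and Klein~\cite{HK1} for all~$|a|<M$, and recently for bosonic Teukolsky fields~\cite{HK2}. In the asymptotically flat cases these proofs use the boundary values of the field at null infinity, which are not available for massive fields. The massive case is stated as open in~\cite[Section~1]{GHW}, even for the exterior region, and again in~\cite[Section~1]{HK1}.

Concerning collapse, Bachelot~\cite{Ba}, Melnyk~\cite{Me} and, with rotation, H\"afner~\cite{Ha} proved the Hawking effect for massive charged fermions. They consider specific initial states outside a reflecting star whose exterior is exactly stationary. The state~\eqref{Cext} first appears rigorously in~\cite{Ha}. Fredenhagen and Haag~\cite{FH} observed that the Hadamard condition at the horizon should be all that matters. Their argument was recently developed into a derivation of the full Unruh state and of its uniqueness~\cite{GMS}, for the massless scalar field in the Schwarzschild geometry and at a physical level of rigor.

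We prove the following statements.
\begin{itemize}
\item[(i)] The Unruh state is a pure Hadamard state in the whole region formed by the exterior, the event horizon and the interior up to (but not including) the Cauchy horizon (Theorem~\ref{thmhad}).
\item[(ii)] Consider an asymptotically flat space-time, possibly with outgoing radiation, which converges locally to the Kerr-Newman geometry. Then every Hadamard state without incoming particles converges at late times to the Unruh state (Theorem~\ref{thmconv}). No symmetry, no rate of convergence and no model of the star are assumed, and the state need not be quasi-free. If the geometry is exactly Kerr-Newman at late times and the Hadamard condition holds uniformly at infinity, then the renormalized currents and the energy-momentum tensor converge as well.
\item[(iii)] The Unruh state is the only stationary Hadamard state without incoming particles (Corollary~\ref{corunique}).
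\item[(iv)] Its renormalized fluxes of charge, energy and angular momentum are
\begin{equation} \label{page}
\frac{1}{2 \pi} \sum_{k \in \mathbb{Z}+\frac{1}{2}} \int_{\R \setminus [-m,m]} \frac{z\;\epsilon(\omega)\, \Gamma_k(\omega)}{1+\exp \big( \frac{2 \pi}{\kappa}\, \epsilon(\omega)\,(\omega-\Omega k - e \Phi) \big)}\: d\omega \qquad \text{with } z=e,\,\omega,\,k \:,
\end{equation}
where~$\epsilon$ is the sign function and~$\Gamma_k(\omega)$ is the total transmission probability (Theorem~\ref{thmflux}). These are the emission rates of Hawking and Page~\cite{Haw, Pa}.
\end{itemize}
For the states of~\cite{FR} we obtain the following consequence.
\begin{Corollary} \label{corFP}
In the exterior Schwarzschild geometry, there is no Borel function~$W : \R \rightarrow [0,1]$ for which the generalized fermionic projector state with density operator~$W(\Sig_m)$ extends to a Hadamard state across the future event horizon.
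\end{Corollary}

From~\cite{GHW} we take the strategy of testing the Hadamard condition on square integrable solutions and of working with two Killing fields. The fact that trapped null geodesics are not superradiant is the key to~\cite{HK1} (see also~\cite{DRS}). The main new step in~(i) replaces null infinity. We show with a high-energy escape estimate that waves from the horizon are smooth along all null geodesics which come from infinity (Proposition~\ref{prpin}). The proof of~(ii) combines a microlocal red-shift estimate at the horizon (Lemma~\ref{lemmared}) with a propagation estimate for massive waves which cross a zone of outgoing radiation (Lemma~\ref{lemmafar}). Separation of variables enters only through the decay theorem of~\cite{FKSY}.

Section~\ref{secprelim} fixes the setting. In Section~\ref{secdecomp} the solution space is decomposed, and in Section~\ref{secunruh} the Hadamard property is proved. Section~\ref{sechawking} treats gravitational collapse, and Section~\ref{secflux} the emission rates. In Section~\ref{secFP} we return to the fermionic signature operator.

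\section{Preliminaries} \label{secprelim}
\subsection{The Kerr-Newman Geometry and its Kruskal Extension}
In Boyer-Lindquist coordinates, the metric and the electromagnetic potential are
\begin{align*}
g &= \frac{\Delta}{\rho^2}\,(dt - a \sin^2 \vartheta\, d\varphi)^2 - \rho^2 \Big( \frac{dr^2}{\Delta} + d\vartheta^2 \Big) - \frac{\sin^2 \vartheta}{\rho^2}\,\big(a\,dt - (r^2+a^2)\, d\varphi \big)^2 \\
A &= \frac{Qr}{\rho^2}\,(dt - a \sin^2 \vartheta\, d\varphi) \:,
\end{align*}
where~$\rho^2=r^2+a^2 \cos^2 \vartheta$ and~$\Delta = r^2-2Mr+a^2+Q^2$. We assume that~$a^2+Q^2<M^2$, denote the zeros of~$\Delta$ by~$r_-<r_+$ and set
\[ \kappa = \frac{r_+-r_-}{2(r_+^2+a^2)}\:,\qquad \Omega = \frac{a}{r_+^2+a^2}\:,\qquad \Phi = \frac{Q r_+}{r_+^2+a^2}\:. \]
The function~$F(r) = (r-r_+)\,(r-r_-)^{-(r_-^2+a^2)/(r_+^2+a^2)}$ has positive derivative on~$(r_-,\infty)$. For~$r>r_+$, the Regge-Wheeler coordinate is~$r_* = r + (2 \kappa)^{-1} \log F$, and
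\[ U = -\sqrt{F}\, e^{-\kappa t}\:,\qquad V = \sqrt{F}\, e^{\kappa t} \]
are the usual Kruskal coordinates multiplied by~$e^{-\kappa r}$. In the coordinates~$(U,V,\vartheta,\varphi-\Omega t)$, the metric and the potential~$A - \Phi\, dt$ extend smoothly to the Kruskal manifold
\[ \tilde{\M} = \big\{ (U,V) \,:\, -UV \in F((r_-,\infty)) \big\} \times S^2 \]
(see~\cite{Ca}), and~$\partial_t + \Omega \partial_\varphi = \kappa\,(V \partial_V - U \partial_U)$. Our space-time and its exterior region are
\[ \M = \{V>0\} \qquad \text{and} \qquad \M_\ext = \{U<0<V\} \:. \]
The event horizon is~$\M \cap \{U=0\}$. The past boundary of~$\M$ is the null hypersurface~$\N = \{V=0\}$.

On~$\M$ we use the time function~$\tau = \kappa^{-1} \log V$ and Cartesian Kerr-Schild coordinates~$x \in \R^3$, for which~$|x|^2 = r^2+a^2 \sin^2 \vartheta$ and~$\partial_\tau = \partial_t$. After a time-independent gauge transformation of~$A$,
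\begin{equation} \label{KS}
g = g_0 - \frac{2Mr-Q^2}{\rho^2}\: \ell \otimes \ell \:,\qquad A = \frac{Qr}{\rho^2}\: \ell \:.
\end{equation}
Here~$g_0$ is the Minkowski metric, and~$\ell$ is a null one-form with~$\ell(\partial_\tau)=1$ whose components are symbols of order zero in~$x$. The flow of~$\partial_\tau$ is denoted by~$\Theta_s$.

As~$2Mr-Q^2>0$ for~$r>r_-$, the covector~$d\tau$ is timelike on~$\M$. By the reflection symmetries of~$\tilde{\M}$ and by continuity,
\begin{equation} \label{causal}
\text{$dU$, $dV$ are future-directed causal, and timelike where~$U \neq 0$ resp.\ $V \neq 0$}\:.
\end{equation}
Hence~$U+V$ is a time function, and each causal diamond lies in a compact coordinate box. Thus~$\tilde{\M}$ is globally hyperbolic, and so are its causally convex subsets~$\M$ and~$\M_\ext$.

\subsection{The Solution Space of the Dirac Equation}
The Dirac equation reads $(\Dir-m) \psi=0$ with~$\Dir = i \gamma^j \nabla_j - e \gamma^j A_j$ and~$m>0$. We denote the spin scalar product by~$\Sl .|. \Sr$. The flux of the current~$\Sl \psi | \gamma^j \phi \Sr$ through a Cauchy surface is a scalar product~$(\psi|\phi)$ on the smooth, spatially compact solutions in~$\tilde{\M}$. The completion~$\tilde{\H}$ embeds continuously in~$L^2_{\mathrm{loc}}$. Therefore, for every compactly supported~$f \in L^2$ the relation
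\begin{equation} \label{km}
(\psi \,|\, k_m f) = \bra \psi | f \ket := \int \Sl \psi | f \Sr \: d\mu \qquad \text{for all~$\psi \in \tilde{\H}$}
\end{equation}
defines a vector~$k_m f \in \tilde{\H}$. Up to a constant, $k_m$ is the causal fundamental solution. The solution spaces~$\H$ of~$\M$ and~$\H_\ext$ of~$\M_\ext$ are the closed subspaces generated by all~$k_m f$ with~$f$ supported in the respective region. Their orthogonal complements consist of the solutions which vanish in that region.

The Lie derivatives~$K = i \mathcal{L}_{\partial_t + \Omega \partial_\varphi}$ and~$J = -i \mathcal{L}_{\partial_\varphi}$ are commuting selfadjoint operators on each of these spaces. The Hamiltonian is
\[ H = K + \Omega J + e \Phi \:. \]
In the gauge~\eqref{KS} it acts as~$i \partial_\tau$. We need one global result on the dynamics. By~\cite[Theorem~1.1]{FKSY}, for every~$\psi \in \H_\ext$ the probability to be in a compact subset of~$\{r>r_+\}$ at time~$t$ tends to zero as~$t \rightarrow \infty$. Testing with compactly supported Cauchy data and taking adjoints gives
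\begin{equation} \label{weak}
e^{-itH} \rightarrow 0 \quad \text{weakly on~$\H_\ext$ as~$t \rightarrow \pm \infty$}\:.
\end{equation}

\subsection{The Hamiltonian Formulation} \label{secham}
We fix any~$r_0 \in (r_-,r_+)$, set~$\Sigma = \{r>r_0\} \subset \R^3$ and regard~$L^2(\Sigma)$ as a subspace of~$L^2(\R^3, \C^4)$ with scalar product~$\la .,. \ra$. For any metric with spacelike level sets of~$\tau$, we use the frame formed by the unit normal and the symmetric orthonormalization of~$\partial_1, \partial_2, \partial_3$. We also absorb the square root of the spatial volume density into the wave function. The Dirac equation then becomes
\begin{equation} \label{ham}
i \partial_\tau \psi = H \psi \:,\qquad H = \tfrac{1}{2} \{ \sa^j, p_j \} + \sfb \:,\qquad p = -i \nabla \:.
\end{equation}
The Hermitian matrices~$\sa^j$ are smooth functions of the metric, and~$\sfb$ is a smooth function of the metric, its first derivatives and the potential. In Minkowski space we get~$H_0 = \alpha \cdot p + m \beta$, whose positive and negative spectral projections we denote by~$\pi_\pm(p)$.

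For~\eqref{KS}, the differences~$\sa^j - \alpha^j$ and~$\sfb - m \beta$ are symbols of order~$-1$. We multiply them by a cutoff function of~$x/R$ which vanishes near the origin and is one near infinity. For large~$R$ this gives an operator~$\tilde{H}$ on~$\R^3$ which is selfadjoint on the Sobolev space~$H^1$ and coincides with~$H$ near infinity. Let~$D = \frac{1}{2}(x \cdot p + p \cdot x)$. Since~$i[p,D]=p$ and~$i[u(x),D] = -x \cdot \nabla u$, we can fix~$R$ so large that
\begin{equation} \label{mourre}
\big\| \big( i [\tilde{H}, D] - \tilde{H} \big) \phi \big\| \leq \tfrac{1}{64}\, \|\tilde{H} \phi\| + c\, \|\phi\| \:.
\end{equation}
We also fix a smooth function~$\eta(r)$ which is one for large~$r$ and is supported in the part of~$\{r>r_+\}$ where~$\tilde{H}=H$.

Solving the Cauchy problem with data at time~$\tau$ gives an isometry~$\jmath_\tau = e^{i \tau H} \jmath_0 : L^2(\Sigma) \rightarrow \H$. Its adjoint is the restriction~$\psi \mapsto \psi(\tau)$. A past-directed causal curve in~$\M$ cannot leave~$\{r>r_0\}$, so the projections~$\jmath_\tau \jmath_\tau^*$ increase as~$\tau$ decreases. In the past of a compact subset of~$\M$ the function~$U$ is bounded from above, and~$F(r) = -U e^{\kappa \tau}$. Hence for~$f \in C^\infty_0(\M)$, the solution~$k_m f$ lies in the range of~$\jmath_\tau$ for all sufficiently negative~$\tau$. It follows that
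\begin{equation} \label{exhaust}
\jmath_\tau \jmath_\tau^* \rightarrow 1 \text{ strongly} \qquad \text{and} \qquad \la \psi(\tau), \phi(\tau) \ra \rightarrow (\psi|\phi) \qquad \text{as~$\tau \rightarrow -\infty$}\:.
\end{equation}

\subsection{Hadamard States}
Let~$\Cone^\pm$ be the set of nonzero null covectors~$\xi$ for which~$\mp \xi$ is future-directed. Thus~$\Cone^+$ corresponds to positive frequency. The principal symbols of~$H$, $J$ and~$K$ are~$E = -\xi(\partial_t)$, $L = \xi(\partial_\varphi)$ and~$E - \Omega L$.

For a family~$\F$ of wave functions which is bounded in~$L^2_{\mathrm{loc}}$, we define~$\WF(\F)$ like the usual wave front set, but with estimates uniform over the family. The standard results of microlocal analysis hold in this uniform sense. Since~$(\Dir+m)(\Dir-m)$ is normally hyperbolic, the wave front set of a family of solutions is a union of bicharacteristics in~$\Cone^+ \cup \Cone^-$.

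The field algebra over a solution space is the $C^*$-algebra generated by operators~$\mathbf{c}(\phi)$ with the canonical anti-commutation relations~$\{\mathbf{c}(\phi), \mathbf{c}^*(\phi')\} = (\phi|\phi')$ and~$\{\mathbf{c}(\phi), \mathbf{c}(\phi')\}=0$. To a state~$\varrho$ we associate the density operators~$C_\pm \geq 0$ by
\[ \varrho\big(\mathbf{c}^*(\phi')\, \mathbf{c}(\phi) \big) = (\phi \,|\, C_- \phi') \:,\qquad C_+ = 1-C_- \:, \]
as well as the families of solutions
\[ \F^\pm = \big\{ C_\pm^{1/2} \phi \,:\, \|\phi\| \leq 1 \big\} \:. \]
\begin{Def}
The state is {\em{Hadamard}} if~$\WF(\F^\pm) \subset \Cone^\pm$.
\end{Def} \noindent
By~\eqref{km}, the two-point distributions~$\Lambda^\pm(f,f') = (k_m f | C_\pm k_m f')$ satisfy
\begin{equation} \label{Lsup}
\Lambda^\pm(f,f)^{1/2} = \sup_{\psi \in \F^\pm} |\bra f | \psi \ket| \:.
\end{equation}
Thus our definition is the microlocal spectrum condition~\cite{SV} in its formulation for vector-valued distributions~\cite{SVW} (see also~\cite[Section~3]{GHW}). All arguments below are symmetric in the two signs of the frequency, and we usually give them for one sign.

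\begin{Lemma} \label{lemmaspec}
Let~$Z$ be one of the operators~$\pm H$, $\pm K$. Let~$\F \subset \H$ be bounded, and assume that~$Z^N 1_{(0,\infty)}(Z)\, \F$ is bounded for every~$N$. Then over~$\M$, the set~$\WF(\F)$ contains no covector at which the principal symbol of~$Z$ is positive.
\end{Lemma}
\begin{proof}
The corresponding Killing field is transversal to the level sets of~$\tau$. We choose coordinates, a frame and a gauge adapted to its flow. Then~$\psi$ becomes the function~$s \mapsto B e^{-isZ} \psi$, where~$B$ is the restriction to a level set and maps~$\H$ continuously to~$L^2_{\mathrm{loc}}$. For~$\theta \in C^\infty_0(\R)$, the vector~$\int \theta(s)\, e^{i \omega s} e^{-isZ} \psi\, ds = \hat{\theta}(Z-\omega) \psi$ decays rapidly as~$\omega \rightarrow +\infty$, uniformly for~$\psi \in \F$.
\end{proof}

\section{Decomposition of the Solution Space} \label{secdecomp}
Over the bifurcation sphere~$\{U=V=0\}$, the spinor bundle is the direct sum of the rank two bundles~$\ker \gamma(\partial_V)$ and~$\ker \gamma(\partial_U)$. The form~$\Sl . | \gamma(\partial_U) . \Sr$ is positive definite on the first summand. We let~$\h$ be the resulting Hilbert space of square integrable sections of this summand. We extend the splitting to~$\tilde{\M}$ by parallel transport along the rays~$s \mapsto (sU,sV)$, and we denote the first component of a wave function by~$\psi^\sharp(U,V) \in \h$.

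On~$\N$, the coordinate~$U$ is an affine parameter and the area element is independent of~$U$. Hence the flux of~$\Sl \psi | \gamma^j \phi \Sr$ through~$\N$ is the scalar product of~$\psi^\sharp(.,0)$ and~$\phi^\sharp(.,0)$ in~$L^2(\R,\h)$. The flow of~$\partial_t + \Omega \partial_\varphi$ permutes the above rays and acts at the bifurcation sphere as a boost. It therefore multiplies~$\psi^\sharp$ by a positive number, which is determined by the invariance of the flux:
\begin{equation} \label{boost}
\big( e^{isK} \psi \big)^\sharp(U,V) = \lambda^{1/2}\, \psi^\sharp\big(\lambda U, V/\lambda \big) \:,\qquad \lambda = e^{\kappa s}\:.
\end{equation}

The next theorem is a form of the asymptotic completeness proved by Daud\'e~\cite{Da} (see also~\cite{Ha}). We derive it directly from~\eqref{weak}, because the lemmas used on the way are needed later.
\begin{Thm} \label{thmdecomp}
There is an isometry~$\W : L^2(\R,\h) \rightarrow \H$ whose adjoint~$\T$ is given on smooth solutions by~$\T \psi = \psi^\sharp(.,0)$. The subspaces
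\[ \H_\hor := \ran \W \qquad \text{and} \qquad \H_\infty := \ker \T \]
reduce~$H$ and~$J$ and have the following properties.
\begin{itemize}
\item[\rm{(i)}] $\H_\ext = \W L^2((-\infty,0),\h) \oplus \H_\infty$.
\item[\rm{(ii)}] Let~$R>r_+$. As~$\tau \rightarrow -\infty$, we have~$1_{\{r>R\}} \psi(\tau) \rightarrow 0$ for~$\psi \in \H_\hor$, and~$1_{\{r<R\}} \psi(\tau) \rightarrow 0$ for~$\psi \in \H_\infty$.
\item[\rm{(iii)}] For~$\psi \in \H_\infty$ and~$q \in C^\infty_0(\R)$, we have~$(q(H) \psi)(\tau) - q(H_0)\, \psi(\tau) \rightarrow 0$ as~$\tau \rightarrow -\infty$. Moreover, $1_{[-m,m]}(H)$ vanishes on~$\H_\infty$.
\end{itemize}
\end{Thm}

\subsection{Waves from the Horizon}
For~$w \in C^\infty_0(\tilde{\M})$ and~$\varepsilon \geq 0$ we set
\[ \psi_\varepsilon = i k_m \big( 1_{\{V>\varepsilon\}} (\Dir-m) w \big) \in \H \:. \]
This vector depends continuously on~$\varepsilon$. By~\eqref{km} and Green's formula, for any smooth~$\psi \in \tilde{\H}$ the number~$(\psi | \psi_\varepsilon)$ is the flux of~$\Sl \psi | \gamma^j w \Sr$ through~$\{V=\varepsilon\}$. For~$\varepsilon>0$ this surface is spacelike. Thus~$\psi_\varepsilon$ is the solution with Cauchy data~$w$ on it, and~$\|\psi_\varepsilon\|^2$ is the flux of~$\Sl w | \gamma^j w \Sr$. Letting~$\varepsilon \searrow 0$ gives~$\|\psi_0\| = \|w^\sharp(.,0)\|$. Therefore
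\[ \W \,:\, w^\sharp(.,0) \mapsto \psi_0 \]
is well-defined and extends to an isometry with the stated adjoint. By~\eqref{boost} and axisymmetry, its range reduces~$K$ and~$J$, and thus~$H$. The relation~$\la \T \psi, w^\sharp(.,0) \ra = (\psi | \psi_0)$ means that for every~$\psi \in \H$,
\begin{equation} \label{jump}
(\Dir-m) \big( 1_{\{V>0\}} \psi \big) = \delta(V)\: \mathsf{s}\, \T \psi \qquad \text{on~$\tilde{\M}$}\:,
\end{equation}
where~$\mathsf{s}$ is a smooth bundle map. Finite propagation speed for~$\psi_\varepsilon$ and~\eqref{causal} show that
\begin{equation} \label{support}
u=0 \text{ for } U<U_0 \qquad \Longrightarrow \qquad \W u = 0 \text{ on } \M \cap \{U<U_0\}\:.
\end{equation}

Let~$\Pi_\pm$ be the positive and negative spectral projections of~$i \partial_U$ on~$L^2(\R,\h)$.
\begin{Lemma} \label{lemmahor}
Let~$\psi \in \H$ with~$\Pi_\pm \T \psi=0$. Then over~$\M$, the set~$\WF(\psi)$ is disjoint from every bicharacteristic in~$\Cone^\pm$ which crosses~$\N$ transversally.
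\end{Lemma}
\begin{proof}
We take the upper sign. By assumption, the right side of~\eqref{jump} has its wave front set in~$\{V=0,\, \xi(\partial_U) \geq 0\}$. The bicharacteristic meets~$\N$ only once, and there~$\xi(\partial_U)<0$. As~$1_{\{V>0\}} \psi$ vanishes for~$V<0$, the claim follows from the propagation of singularities.
\end{proof}

\subsection{The Past of a Null Geodesic}
For~$Q=0$, the next lemma is essentially contained in~\cite{HK1}.
\begin{Lemma} \label{lemmageo}
Every bicharacteristic in~$\Cone^+$ over~$\M$ is of at least one of the following types:
\begin{itemize}
\item[\rm{(a)}] In the past it crosses~$\N$ transversally.
\item[\rm{(b)}] In the past~$r$ tends to infinity, and~$E>0$.
\item[\rm{(c)}] It meets~$\M_\ext$, and both~$E>0$ and~$E-\Omega L>0$.
\end{itemize}
The same holds in~$\Cone^-$ with reversed inequalities.
\end{Lemma}
\begin{proof}
We consider the past half of the geodesic in~$\M$. If~$U$ is bounded from below, then by~\eqref{causal} this half stays in a compact subset of~$\tilde{\M}$. By strong causality it must reach~$\N$. It does so transversally, because a null geodesic tangent to~$\N$ is a generator of~$\N$. This is case~(a).

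Otherwise~$U \rightarrow -\infty$, and we may assume that the half geodesic lies in~$\M_\ext$. In a suitable future-directed parametrization, Carter's equations~\cite{Ca} read
\[ \dot{r}^2 = \mathcal{R}(r) := \mathcal{P}^2 - \Delta \mathcal{K}\:,\qquad \ddot{r} = \frac{\mathcal{R}'(r)}{2}\:,\qquad \dot{t} = \frac{(r^2+a^2)\, \mathcal{P}}{\Delta} + a\,(L - aE \sin^2 \vartheta)\:, \]
where~$\mathcal{P}(r) = (r^2+a^2) E - aL$, and~$\mathcal{K} = \dot{\vartheta}^2 + (L/\sin \vartheta - aE \sin \vartheta)^2$ is constant. Since~$(r^2+a^2) \partial_t + a \partial_\varphi$ is timelike in~$\M_\ext$, we have~$\mathcal{P}>0$ along the geodesic. Note that~$\mathcal{P}(r_+) = (r_+^2+a^2)(E-\Omega L)$.

If~$\mathcal{K}=0$, then~$\mathcal{P}(r) = (r^2+a^2 \cos^2 \vartheta) E$, and we are in case~(c). So let~$\mathcal{K}>0$. If~$r$ is unbounded, the geodesic enters the region where~$\partial_t$ is timelike. Then~$E>0$, the function~$\mathcal{R}$ has no large zeros, and we are in case~(b).

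Let~$r$ be bounded, so that~$t \rightarrow -\infty$. Suppose that~$\inf r = r_+$. Then~$\mathcal{P}(r_+) \geq 0$. Equality is impossible, because it would make~$\mathcal{R}$ negative just above~$r_+$. Hence~$\mathcal{R}(r_+)>0$, and~$r_+$ is reached at a finite parameter value with~$\dot{r}>0$. Near this value,
\[ \dot{t} - \dot{r}_* = \frac{(r^2+a^2)\, \mathcal{K}}{\mathcal{P} + \dot{r}} + a\,(L - aE \sin^2 \vartheta) \]
is bounded. Thus~$U = -e^{-\kappa(t-r_*+r)}$ stays bounded, a contradiction.

Therefore~$r$ stays in a compact subinterval of~$(r_+,\infty)$. Then~$\dot{t}$ and~$\dot{r}$ are bounded, so the parameter range is infinite and~$\ddot{r}$ cannot stay away from zero. In the closure of the range of~$r$ we thus find a point~$r_1$ with~$\mathcal{R} \geq 0$, $\mathcal{P} \geq 0$ and~$\mathcal{R}' = 4 r_1 E \mathcal{P} - \Delta' \mathcal{K}=0$. This gives~$E>0$. Using~$\Delta'(r_1) \leq 2 (r_1-r_-)$, it also gives
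\[ \mathcal{P}(r_1) \geq \frac{4 r_1 E\, \Delta(r_1)}{\Delta'(r_1)} \geq 2 r_1 E\, (r_1-r_+) > E\,(r_1^2-r_+^2) = \mathcal{P}(r_1) - \mathcal{P}(r_+) \:. \]
Hence~$\mathcal{P}(r_+)>0$, and we are in case~(c).
\end{proof}

\subsection{Waves from Infinity}
\begin{proof}[Proof of Theorem~\ref{thmdecomp}]
(i) By~\eqref{support}, the vectors in~$\W L^2((0,\infty),\h)$ vanish on~$\M_\ext$. Conversely, let~$\psi \in \H$ vanish on~$\M_\ext$. By~\eqref{jump}, $\T \psi$ vanishes for~$U<0$. Hence~$\psi' = \psi - \W \T \psi$ vanishes on~$\M_\ext$ and has zero trace. Again by~\eqref{jump}, the function~$1_{\{V>0\}} \psi'$ solves the Dirac equation on~$\tilde{\M}$. It is supported in the past compact set~$\{U,V \geq 0\}$ and is therefore zero. Thus~$\psi'=0$. Taking orthogonal complements gives~(i).

(ii) On~$\{r>R\}$ we have~$U<-F(R)\, e^{-\kappa \tau}$. The claim for~$\H_\hor$ thus follows from~\eqref{support} and density. For~$\H_\infty$ it suffices to consider the subspaces~$1_{[-\lambda,\lambda]}(H) \H_\infty$. Their elements are smooth along bicharacteristics of type~(a) by Lemma~\ref{lemmahor}, and along those of types~(b) and~(c) by Lemma~\ref{lemmaspec}. Hence they are smooth on~$\M$. By the closed graph theorem, the map~$\psi \mapsto 1_{\{r<R\}} \psi(0)$ is compact on such a subspace. Since~$\psi(\tau) = (e^{-i \tau H} \psi)(0)$, the claim follows from~(i) and~\eqref{weak}.

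(iii) We may again assume that~$\psi$ has bounded energy. Then~$\tilde{H} \eta \psi(\tau) = \eta (H \psi)(\tau) + [H,\eta] \psi(\tau)$ is bounded in~$L^2$, so~$\eta \psi(\tau)$ is bounded in~$H^1$. By the argument for~(ii), $\psi(\tau)$ tends to zero locally with all derivatives. Hence
\[ (i \partial_\tau - H_0)\, \eta \psi = (\tilde{H}-H_0)\, \eta \psi - [H,\eta]\, \psi \rightarrow 0 \qquad \text{in~$L^2$ as~$\tau \rightarrow -\infty$}\:. \]
Duhamel's formula yields~$\psi(\tau+s) - e^{-isH_0} \psi(\tau) \rightarrow 0$ for every~$s$. Integrating against the Fourier transform of~$q$ gives the first claim. Together with~\eqref{exhaust}, it shows that~$q(H) \psi=0$ if~$q$ is supported in~$(-m,m)$. By~\eqref{weak}, the points~$\pm m$ are not eigenvalues.
\end{proof}

\section{The Unruh State} \label{secunruh}
We set
\[ \H^\pm_\hor = \W\, \Pi_\pm L^2(\R,\h)\:,\qquad \H^\pm_\infty = 1_{(0,\infty)}(\pm H)\, \H_\infty \:,\qquad \H^\pm = \H^\pm_\hor \oplus \H^\pm_\infty \:. \]
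The {\em{Unruh state}}~$\varrho_\Un$ is the quasi-free state whose density operators~$C^\Un_\pm$ are the orthogonal projections onto~$\H^\pm$.

\begin{Thm} \label{thmhad} {\bf{(Hadamard property)}}
For all~$m>0$, $e \in \R$ and~$a^2+Q^2<M^2$, the Unruh state is a pure, stationary and axisymmetric Hadamard state on~$\M$. Its restriction to~$\M_\ext$ has the density operator~\eqref{Cext}, where~$P$ is the projection of~$\H_\ext$ onto~$\W L^2((-\infty,0),\h)$.
\end{Thm}

The difficulty lies in the null geodesics with~$E>0$ but~$E-\Omega L \leq 0$. At these frequencies the waves from the horizon are occupied with probability of order one, although the energy is positive. We must show that these waves do not reach such geodesics. Our tool is the following result.

\begin{Thm} \label{thmHSS} {\bf{(Hunziker, Sigal and Soffer~\cite[Theorem~1.1]{HSS})}}
Let~$\mathsf{L}$ and~$\mathsf{A}$ be selfadjoint operators such that, for every~$q \in C^\infty_0(\R)$, all iterated commutators of~$q(\mathsf{L})$ with~$\mathsf{A}$ are bounded. Assume that~$1_I(\mathsf{L})\, i[\mathsf{L},\mathsf{A}]\, 1_I(\mathsf{L}) \geq v_0\, 1_I(\mathsf{L})$ for an open interval~$I$. Then for~$q \in C^\infty_0(I)$, $0<v<v_0$ and every~$N$,
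\[ \big\| 1_{\{\mathsf{A}<y+vs\}}\, e^{-is\mathsf{L}}\, q(\mathsf{L})\, 1_{\{\mathsf{A}>y\}} \big\| \leq c_N\, s^{-N} \qquad \text{for all~$s>0$ and~$y \in \R$}\:. \]
\end{Thm}

\begin{Lemma} \label{lemmaescape}
For every~$\chi \in C^\infty_0(\R^3)$ there are~$T_0, \lambda_0 \geq 1$ such that for all~$q \in C^\infty_0(\{\frac{1}{2}<|\omega|<2\})$ and all~$N$,
\[ \big\| \chi\, e^{-it \tilde{H}}\, q(\tilde{H}/\lambda)\, \chi \big\| \leq c_N\, (\lambda t)^{-N} \qquad \text{for~$t \geq T_0$ and dyadic~$\lambda \geq \lambda_0$}\:. \]
\end{Lemma}
\begin{proof}
Let~$q$ be supported in~$(\frac{1}{2},2)$; for negative energies one replaces~$D$ by~$-D$. To obtain uniformity in~$\lambda$, we apply Theorem~\ref{thmHSS} to the direct sums
\[ \mathsf{L} = \bigoplus_{\lambda \geq \lambda_0} \tilde{H}/\lambda \:,\qquad \mathsf{A} = \bigoplus_{\lambda \geq \lambda_0} D \:. \]
The coefficients of~$\tilde{H}$ are symbols of order zero, so~$e^{isD} \tilde{H} e^{-isD}$ depends smoothly on~$s$ as an operator from~$H^1$ to~$L^2$. Moreover, $\lambda^{-1} \|\phi\|_{H^1} \lesssim \|\tilde{H} \phi/\lambda\| + \|\phi\|$ uniformly in~$\lambda$. The Helffer-Sj\"ostrand formula then gives the required bounds on the commutators. By~\eqref{mourre}, for large~$\lambda_0$ the positivity condition holds with~$I=(\frac{1}{4},4)$ and~$v_0=\frac{1}{8}$. Choosing~$v=\frac{1}{10}$, $s=\lambda t$ and~$y=-\lambda t/20$, we get
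\begin{equation} \label{esc1}
\big\| 1_{\{|D|<\lambda t/20\}}\, e^{-it \tilde{H}}\, q(\tilde{H}/\lambda)\, 1_{\{|D|<\lambda t/20\}} \big\| \leq c_N\, (\lambda t)^{-N} \:.
\end{equation}

Next, fix~$\tilde{q} \in C^\infty_0(\R)$ equal to one on~$[-2,2]$. We claim that there is~$c_1>0$ with
\begin{equation} \label{esc2}
\big\| 1_{\{|D| \geq y\}}\, \tilde{q}(\tilde{H}/\lambda)\, \chi \big\| \leq c_N\, y^{-N} \qquad \text{for all~$y \geq c_1 \lambda$}\:.
\end{equation}
We use the semiclassical functional calculus with parameter~$1/\lambda$ (see~\cite[Chapter~8]{DS}; the proof is the same for Hermitian matrix symbols). It shows that, up to an error which is~$O(\lambda^{-\infty})$ from~$L^2$ to the Schwartz space, the operator~$\tilde{q}(\tilde{H}/\lambda) \chi$ has a left symbol~$b(x,\xi)$ which is bounded in~$C^\infty$ and supported in a fixed compact set. The error clearly satisfies~\eqref{esc2}. The main part maps a unit vector to a superposition, of total weight~$O(\lambda^{3/2})$, of the functions~$e^{i \lambda x \cdot \xi}\, b(x,\xi)$. The operator~$D$ is diagonalized by multiplying by~$|x|^{3/2}$ and taking the Fourier transform in~$\log |x|$. At the spectral value~$y'$, the phase~$\lambda x \cdot \xi - y' \log |x|$ has the derivative~$\lambda x \cdot \xi - y'$ with respect to~$\log|x|$, and its higher derivatives are~$O(\lambda)$. If~$|y'| \geq c_1 \lambda$ with~$c_1$ large, the first derivative has absolute value at least~$|y'|/2$. Integrating by parts proves~\eqref{esc2}.

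We now write~$q = \tilde{q} q \tilde{q}$ and use~\eqref{esc2} and its adjoint with~$y = \lambda t/20$. This reduces the lemma to~\eqref{esc1}, with~$T_0 = \max(1, 20 c_1)$.
\end{proof}

\begin{Prp} \label{prpin}
The wave front set of any~$\psi \in \H_\hor$ is disjoint from all bicharacteristics of type~{\rm{(b)}}.
\end{Prp}
\begin{proof}
Let~$\gamma$ be such a bicharacteristic, parametrized by~$\tau$. After a time translation, we may assume that~$\eta=1$ near~$\gamma(\tau)$ for all~$\tau \leq 0$. The function~$w = \eta \psi$ satisfies
\[ (i \partial_\tau - \tilde{H})\, w = f := -[H,\eta]\, \psi \:. \]
Here~$f(\tau)$ is bounded in~$L^2$ and supported in a fixed compact set. We choose~$\chi \in C^\infty_0(\R^3)$ equal to one on this set and near the position of~$\gamma(0)$, and we set~$T=T_0+1$. By Theorem~\ref{thmdecomp}~(ii), $w(\tau)$ tends to zero in~$L^2$ as~$\tau \rightarrow -\infty$. Therefore
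\[ w_0(\tau) := e^{-i(\tau+T) \tilde{H}}\, w(-T) = -i \int_{-\infty}^{-T} e^{-i(\tau-s) \tilde{H}}\, \chi f(s)\: ds \]
as an improper integral in~$L^2$. For~$|\tau| \leq 1$ and~$q$ as in Lemma~\ref{lemmaescape}, it follows that~$\chi\, q(\tilde{H}/\lambda)\, w_0(\tau) = O(\lambda^{-\infty})$ in~$L^2$. The same holds for all derivatives in~$\tau$, as one sees by replacing~$q(\omega)$ by~$\omega^n q(\omega)$. We sum over a dyadic partition of unity, noting that the part of bounded energy is smooth in~$\tau$. Thus~$\chi w_0$ is a smooth function of~$\tau \in (-1,1)$ with values in~$L^2$. Since~$E \neq 0$ on~$\gamma$, we conclude that~$\gamma(0) \notin \WF(w_0)$.

The difference~$w-w_0$ vanishes at time~$-T$, and its source~$f$ vanishes near~$\gamma$. By finite propagation speed, $w-w_0$ vanishes near the base point of~$\gamma(-T)$. It solves the Dirac equation near~$\gamma([-T,0])$, so propagation of singularities gives~$\gamma(0) \notin \WF(w-w_0)$. Hence~$\gamma(0) \notin \WF(\psi)$.
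\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmhad}]
The state is pure because~$C^\Un_\pm$ are projections. It is invariant because~$\Pi_\pm$ commute with dilations and rotations.

We next recall Unruh's computation. By~\eqref{boost}, the operator~$K$ acts on traces as~$-i \kappa (U \partial_U + \frac{1}{2})$. Its generalized eigenfunctions for the eigenvalue~$\omega$ are~$|U|^{-1/2+i \omega/\kappa}$ on the two half-lines. In this two-dimensional space, $\Pi_-$ projects onto~$(U+i0)^{-1/2+i \omega/\kappa}$, whose coefficients on~$U>0$ and~$U<0$ are~$1$ and~$-i e^{-\pi \omega/\kappa}$. Hence
\begin{equation} \label{KMS}
1_{\{U<0\}}\, \Pi_-\, 1_{\{U<0\}} = f_\kappa(K)\, 1_{\{U<0\}} \:.
\end{equation}
Together with Theorem~\ref{thmdecomp}~(i), this gives~\eqref{Cext}.

It remains to show that~$\WF(\psi) \cap \Cone^+ = \emptyset$ for each~$\psi \in \H^-$. The uniformity on the unit ball then follows from the closed graph theorem. We go through the types of Lemma~\ref{lemmageo}. Type~(a) is excluded by Lemma~\ref{lemmahor}. For~$\psi \in \H^-_\infty$, types~(b) and~(c) are excluded by Lemma~\ref{lemmaspec} with~$Z=H$. For~$\psi \in \H^-_\hor$, type~(b) is excluded by Proposition~\ref{prpin}. Finally, such a~$\psi$ coincides on~$\M_\ext$ with~$\W 1_{\{U<0\}} \Pi_- \T \psi$. By~\eqref{KMS} and the polar decomposition, this vector lies in the range of~$f_\kappa(K)^{1/2}$. As~$f_\kappa$ decays exponentially at~$+\infty$, Lemma~\ref{lemmaspec} with~$Z=K$ excludes type~(c).
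\end{proof}

\section{The Hawking Effect} \label{sechawking}
\subsection{Collapse Space-Times and States without Influx}
We only describe the part of space-time after the black hole has formed. What happened before enters through the state at time~$\tau=0$. We write~$\la x \ra = (1+|x|^2)^{1/2}$.

\begin{Def} \label{defcollapse}
A {\em{collapse space-time}} is given by a smooth Lorentzian metric~$g'$ and a smooth potential~$A'$ on~$[0,\infty) \times \overline{\Sigma}$ with the following properties.
\begin{itemize}
\item[\rm{(1)}] The covector~$d\tau$ is timelike and future-directed, and so is~$-dr$ at~$r=r_0$.
\item[\rm{(2)}] As~$t \rightarrow \infty$, the translates~$\Theta_t^*(g',A')$ converge to~\eqref{KS} in~$C^\infty$ on compact subsets of~$\R \times \overline{\Sigma}$.
\item[\rm{(3)}] For some~$\sigma \in (\frac{3}{4},1]$, the components of~$g'-g_0$ and~$A'$ are~$O(\la x \ra^{-\sigma})$ uniformly in~$\tau$. Their first and second space-time derivatives are~$O(\mu)$, where
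\[ \mu(\tau,x) = \la x \ra^{-\sigma} \Big( \la x \ra^{-1} + \big\la \tau-|x| \big\ra^{-1} \Big) \:. \]
\end{itemize}
\end{Def} \noindent
The last term allows for outgoing gravitational and electromagnetic radiation and for the accompanying loss of mass. No field equations are imposed. The Kerr-Newman geometry itself is an example.

Let~$H(\tau)$ be the Hamiltonian~\eqref{ham} of~$(g',A')$. By~(1), a solution with compactly supported data at time~$t$ stays away from~$r=r_0$ at earlier times. The backward propagator~$\U(\tau,t)$, $\tau \leq t$, is therefore an isometry of~$L^2(\Sigma)$. The forward propagator is its adjoint. We consider states~$\varrho$ on the field algebra over~$L^2(\Sigma)$, and we identify the elements of~$\F^\pm$ with the solutions for~$\tau>0$ which have these initial data. The state at time~$t$, denoted by~$\varrho_t$, is the composition of~$\varrho$ with the map~$\mathbf{c}(\phi) \mapsto \mathbf{c}(\U(0,t) \phi)$. States on~$\M$ are restricted to the same algebra by means of~$\jmath_0$.

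\begin{Def} \label{defin}
A bounded sequence~$(\phi_j)$ in~$L^2(\Sigma)$ is {\em{incoming with sign~$\pm$}} if there are a unit vector~$n \in \R^3$ and a compact set~$\Xi \subset \{ \pm n \cdot \xi<0\}$ such that
\[ \phi_j - 1_\Xi(p)\, \pi_\pm(p)\, \phi_j \rightarrow 0 \qquad \text{and} \qquad 1_{\{n \cdot x<R\}}\, \phi_j \rightarrow 0 \quad \text{for every~$R$}\:. \]
It is {\em{outgoing}} if instead~$\Xi \subset \{ \pm n \cdot \xi>0\}$. A state has {\em{no influx}} if~$C_\mp \phi_j \rightarrow 0$ for every incoming sequence with sign~$\pm$.
\end{Def} \noindent
In words, there are no particles or anti-particles arbitrarily far away which move towards the black hole. The condition holds in particular if the state approaches the Minkowski vacuum at spatial infinity, in the sense that~$\|1_{\{r>R\}} (C_- - \pi_-(p)) 1_{\{r>R\}}\| \rightarrow 0$ as~$R \rightarrow \infty$.

\begin{Thm} \label{thmconv} {\bf{(convergence to the Unruh state)}}
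Let~$\varrho$ be a Hadamard state without influx in a collapse space-time.
\begin{itemize}
\item[\rm{(i)}] For every element~$O$ of the field algebra over~$L^2(\Sigma)$,
\[ \lim_{t \rightarrow \infty} \varrho_t(O) = \varrho_\Un(O) \:. \]
\item[\rm{(ii)}] Assume in addition that~$(g',A')$ is given by~\eqref{KS}, and that there are~$R$ and~$\theta \in C^\infty_0((0,1))$ with~$\int \theta=1$ such that for all~$N$,
\begin{equation} \label{unif}
\sup_{\psi \in \F^\pm} \Big\| \int \theta(\tau)\, e^{\mp i \omega \tau}\, \psi(\tau)\: d\tau \Big\|_{L^2(r>R)} \leq c_N\, \omega^{-N} \qquad (\omega \geq 1)\:.
\end{equation}
Then the differences~$\Theta_t^* \Lambda^\pm - \Lambda^\pm_\Un$ of the two-point distributions tend to zero in~$C^\infty$ on compact subsets of~$\{r>r_0\} \times \{r>r_0\}$.
\end{itemize}
\end{Thm} \noindent
On bounded parts of~$\{r>R\}$ with~$R$ large, the estimate~\eqref{unif} is a consequence of the Hadamard condition. It thus only asks for uniformity at infinity. Part~(ii) implies that the renormalized current and energy-momentum tensor converge, with all derivatives, to those of the Unruh state.

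\begin{Corollary} \label{corunique}
The Unruh state is the only stationary Hadamard state on~$\M$ without influx.
\end{Corollary}

The idea of the proof is to reduce everything to a statement on classical waves. We let~$\F^\pm_\infty$ be the set of all~$\Psi \in \H$ for which there are~$\psi_j \in \F^\pm$ and~$t_j \rightarrow \infty$ with
\begin{equation} \label{limit}
\psi_j(t_j+\tau) \rightarrow \Psi(\tau) \qquad \text{weakly in~$L^2(\Sigma)$ for every~$\tau \in \R$}\:.
\end{equation}
These sets lie in the unit ball and are invariant under~$e^{isH}$.

Every sequence~$(\psi_j,t_j)$ with~$t_j \rightarrow \infty$ has a subsequence which converges in this sense. Indeed, by Definition~\ref{defcollapse}~(2) and Duhamel's formula,
\begin{equation} \label{Uconv}
\U(t+\tau',t+\tau) \rightarrow \jmath_{\tau'}^*\, \jmath_\tau \qquad \text{strongly as~$t \rightarrow \infty$} \quad (\tau' \leq \tau)\:.
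\end{equation}
We choose a subsequence for which~$\psi_j(t_j-l)$ has a weak limit~$\phi_l$ for each~$l \in \mathbb{N}$. By~\eqref{Uconv}, the vector~$\jmath_{-l} \phi_l$ is the projection of~$\jmath_{-l-1} \phi_{l+1}$ onto the range of~$\jmath_{-l}$. Being bounded, these vectors converge to some~$\Psi \in \H$, and~\eqref{Uconv} gives~\eqref{limit}.

In the next two subsections we prove that~$\F^\pm_\infty \subset \H^\pm$.

\subsection{The Red-Shift at the Event Horizon}
We first show that the Hadamard condition at the horizon holds uniformly in time. This is a microlocal version of the red-shift estimates in~\cite{DR, Va}.

A null covector over~$\N$ which is not conormal to~$\N$ is determined by its restriction~$-\nu\, dU + \xi'$ to~$T\N$, where~$\xi' \in T^*S^2$. Every restriction with~$\nu \neq 0$ occurs. Thus~$(U,\nu,\xi')$ with~$\nu>0$ are coordinates on the open set of bicharacteristics of type~(a) in~$\Cone^+$. The generators of the event horizon correspond to~$U=0$, $\xi'=0$. The time translation~$\Theta_s$ acts by
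\begin{equation} \label{scale}
\big(U,\,\nu,\,|\xi'| \big) \mapsto \big( e^{-\kappa s} U,\, e^{\kappa s} \nu,\, |\xi'| \big) \:.
\end{equation}
Let~$s_1 = \kappa^{-1} \log 4$. We fix~$\delta>0$ so small that the bicharacteristics with~$|U| \leq 2 \delta$ and~$|\xi'| \leq 2 \delta \nu$ stay over a compact subset of~$\{r>r_0\}$ for~$|\tau| \leq 2 s_1$. We introduce the compact set
\[ \mathcal{Z} = \big\{ \tau=0,\; |U| \leq \delta,\; |\xi'| \leq \delta \nu,\; 1 \leq \nu \leq 2 \big\} \subset \Cone^+ \:. \]
Here and in the next proof, $(U,\nu,\xi')$ refers to the bicharacteristic through the given covector.

\begin{Lemma} \label{lemmared}
For every Hadamard state in a collapse space-time there is~$t_0$ such that the wave front set of the family~$\{ \Theta_t^* \psi : \psi \in \F^-,\, t \geq t_0\}$ is disjoint from~$\mathcal{Z}$.
\end{Lemma}
\begin{proof}
We choose~$b \in C^\infty_0(T^* \{r>r_0\})$ equal to one near~$\mathcal{Z}$, such that its support avoids~$\Cone^-$ and the zero section and satisfies
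\[ \supp b \cap \Cone^+ \subset \big\{ |\tau|<s_1,\; |U|<2 \delta,\; |\xi'|<2 \delta \nu,\; \tfrac{1}{2}<\nu<4 \big\} \:. \]
Let~$B_h$, $0<h \leq 1$, be a compactly supported semiclassical quantization of~$b$. By~\eqref{scale}, every null covector in~$\Theta_{s_1}(\supp b)$ lies on a bicharacteristic with~$|U|<\delta$, $|\xi'|<\delta \nu$ and~$2<\nu<16$. This bicharacteristic passes through one of the dilated sets~$2^l \mathcal{Z}$, $l=1,2,3$. On this set~$B_{h/2^l}$ is elliptic as an operator with semiclassical parameter~$h$. By compactness, this geometric property persists for the metrics~$\Theta_t^* g'$ with~$t \geq t_0$. So does the fact that~$\supp b$ contains no null covector of negative frequency.

The function~$\phi = \Theta_t^* \psi$ solves a normally hyperbolic equation for the metric~$\Theta_t^* g'$, and~$\|\phi(\tau)\| \leq 1$. The semiclassical elliptic and propagation estimates (see~\cite[Appendix~E]{DZ}) therefore give
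\begin{equation} \label{step}
\|B_h\, \Theta_{s_1}^* \phi\|_{L^2} \leq c_0 \sum_{l=1}^3 \|B_{h/2^l}\, \phi\|_{L^2} + c_N\, h^N \:.
\end{equation}
The constants do not depend on~$t \geq t_0$, because these estimates are locally uniform in the coefficients, and the coefficients converge in~$C^\infty$. The constant~$c_0$ can be chosen independent of~$N$. Indeed, the commutator argument yields~\eqref{step} with a fixed constant, up to a microlocalized term carrying a factor~$h^{1/2}$. This term is controlled by the estimate of order~$N$, and it adds at most one to~$c_0$ once~$h$ is small depending on~$N$. For the remaining~$h$ one increases~$c_N$.

We now set
\[ M_N(t) = \sup_{\psi \in \F^-}\; \sup_{0<h \leq 1}\; h^{-N}\, \|B_h\, \Theta_t^* \psi\|_{L^2} \:. \]
By the Hadamard condition, $M_N$ is bounded on~$[t_0,t_0+s_1]$. By~\eqref{step},
\[ M_N(t+s_1) \leq 3 c_0\, 2^{-N} M_N(t) + c_N \:. \]
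Hence~$M_N$ is bounded on~$[t_0,\infty)$ for all large~$N$, which is the claim.
\end{proof}

The next step is a scaling argument in the spirit of~\cite{FH, KW}. It needs no assumption on the state at infinity.
\begin{Prp} \label{prphor}
For every Hadamard state in a collapse space-time, $\F^\pm_\infty$ is orthogonal to~$\H^\mp_\hor$.
\end{Prp}
\begin{proof}
Let~$\zeta \in C^\infty_0(\R)$ be equal to one near zero and have small support. For all~$\psi \in \H$ and~$V>0$,
\[ \int \big\| \zeta(UV)\, \psi^\sharp(U,V) \big\|_\h^2\: dU \leq c\, \|\psi\|^2 \:. \]
For~$V=1$ this is the bound on the Cauchy data at~$\tau=0$, and for other~$V$ it follows from~\eqref{boost}. Approximating by smooth solutions, we conclude that
\begin{equation} \label{weaktrace}
\zeta(UV)\, \psi^\sharp(U,V) \rightarrow (\T \psi)(U) \qquad \text{weakly in~$L^2(\R,\h)$ as~$V \searrow 0$}\:.
\end{equation}

The bounds of Lemma~\ref{lemmared} pass to weak limits. As~$\F^-_\infty$ is translation invariant, its wave front set does not contain~$-dU$ at any point of the event horizon. The same holds at all other points of~$\M$, because there~$dU$ is timelike. Now let~$\Psi \in \F^-_\infty$ and~$\Psi_\lambda = e^{isK} \Psi$ with~$\lambda = e^{\kappa s}$. This vector differs from~$e^{isH} \Psi \in \F^-_\infty$ by a rotation and a phase. Hence~$-dU$ is not in the wave front set of the family~$(\Psi_\lambda)$ either.

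We choose a smooth section~$y \in \h$ and~$\theta \in C^\infty_0((0,\infty))$ with~$\int \theta=1$, and we consider the push-forward
\[ G_\lambda(U) = \int \theta(V)\, \zeta(UV)\, \big\la y, \Psi_\lambda^\sharp(U,V) \big\ra_\h \: dV \:. \]
By what we just showed, $\int G_\lambda(U)\, e^{i \nu U} dU$ decays rapidly as~$\nu \rightarrow +\infty$, uniformly in~$\lambda$. Thus for~$u(U) = \int \hat{u}(\nu)\, e^{-i \nu U} d\nu$ with~$\hat{u} \in C^\infty_0((0,\infty))$,
\[ \int \lambda^{1/2}\: \overline{u(\lambda U)}\: G_\lambda(U)\: dU \rightarrow 0 \qquad \text{as~$\lambda \rightarrow \infty$}\:. \]
By~\eqref{boost}, this integral is equal to
\[ \int \theta(V) \int \overline{u(U)}\: \zeta(UV/\lambda)\, \big\la y, \Psi^\sharp(U,V/\lambda) \big\ra_\h\: dU\, dV \:, \]
which converges to~$\la u \otimes y, \T \Psi \ra$ by~\eqref{weaktrace}. Hence~$\Pi_+ \T \Psi=0$.
\end{proof}

\subsection{Propagation in the Asymptotic End}
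\begin{Lemma} \label{lemmafar}
In a collapse space-time, let~$0 \leq \tau_j \leq t_j$ be arbitrary. If~$(\phi_j)$ is incoming, then~$(\U(\tau_j,t_j)\, \phi_j)$ is incoming with the same sign. If~$(\phi_j)$ is outgoing, then so is~$(\U(\tau_j,t_j)^* \phi_j)$.
\end{Lemma}
\begin{proof}
We treat an incoming sequence with sign~$+$ and~$\|\phi_j\| \leq 1$. The argument uses only that the norm does not increase under the evolution, and it applies to the other cases after reversing signs.

Let~$v(\xi) = \xi/\sqrt{\xi^2+m^2}$. We choose~$\chi \in C^\infty_0(\{n \cdot \xi<0\})$ with~$0 \leq \chi \leq 1$ and~$\chi=1$ on~$\Xi$, and~$c>0$ such that~$-n \cdot v \geq 2c$ on~$\supp \chi$. Let~$G$ be a function which vanishes on~$(-\infty,c]$, is one on~$[2c,\infty)$ and satisfies~$G'=\zeta^2$ with~$\zeta$ smooth. Given~$\psi(\tau) = \U(\tau,t) \phi$ with~$\|\phi\| \leq 1$, we use the variable~$s=s_0+t-\tau$, where~$s_0$ is large. The constants below are independent of~$\phi$, $t$ and~$s_0$.

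{\em{Step 1: An approximately conserved projection.}} For large~$|x|$ and~$\xi \in \supp \chi$, the matrix~$\sa^j \xi_j + \sfb$ is close to~$\alpha \cdot \xi + m \beta$. Its positive spectral projection~$\pi(\tau,x,\xi)$ is therefore a smooth function of~$\sa^j$, $\sfb$ and~$\xi$. Let~$X$ be the operator with left symbol~$\chi \pi$, and set~$z = X \eta \psi$. We only evaluate~$z$ where~$n \cdot x \geq cs$.

The integral kernels of~$X$, $X - (\chi \pi_+)(p)$ and~$\partial_\tau X$ are~$O(\la x-y \ra^{-\infty})$ times~$1$, $\la x \ra^{-\sigma}$ and~$\mu(\tau,x)$, respectively. To estimate~$[H(\tau),X]$, we freeze the coefficients of~$H(\tau)$ at~$x$ (for this purpose they are extended to~$\R^3$ by a cutoff). The frozen commutator vanishes because~$\pi$ commutes with~$\sa^j \xi_j + \sfb$. Each remaining term contains a first derivative of the coefficients or the difference of their values at~$x$ and~$y$. Since~$\mu(\tau,y) \lesssim \la x-y \ra^2 \mu(\tau,x)$, these terms have kernels~$\mu(\tau,x)\, O(\la x-y \ra^{-\infty})$. The same bound holds for~$X [H(\tau),\eta]$, because the second factor is compactly supported. We conclude that
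\begin{equation} \label{err}
f := \big(i \partial_\tau - H(\tau) \big) z \qquad \text{satisfies} \qquad |f| \lesssim \mu\: \big( \la . \ra^{-4} * |\psi| \big) \:.
\end{equation}

{\em{Step 2: Crossing the radiation zone.}} Let~$u=\tau-|x|$. For free waves with momenta in a fixed compact set we have
\begin{equation} \label{cross}
\big\| \la u \ra^{-1} e^{-i \tau H_0} w \big\|_{L^2(\R^4)} \lesssim \|w\| \:.
\end{equation}
Indeed, since~$m>0$, the group velocities are bounded by a constant less than one. For~$\tilde{\chi} \in C^\infty_0$, the convolution kernel of~$e^{-i \tau H_0} |\tilde{\chi}(p)|^2$ thus decays rapidly in~$(\tau,x)$ in the region~$|x| \geq |\tau|-2$. The difference of any two points of a slab~$\{|u-l| \leq 1\}$ lies in this region. By the~$TT^*$ argument and Schur's test, the~$L^2$-norm of the wave on each slab is~$O(\|w\|)$. Summing the squares over~$l \in \mathbb{Z}$ with weights~$\la l \ra^{-2}$ gives~\eqref{cross}.

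For~$S \geq s_0$ let~$Q_S = \{S \leq s \leq 2S,\; \tau \geq 0,\; n \cdot x \geq cs\}$. Let~$\tilde{\chi} \in C^\infty_0$ be one on~$\supp \chi$. Let~$\eta_S$ be a cutoff function of~$x/S$ which vanishes for~$|x| \leq cS/4$ and is one for~$|x| \geq cS/2$. The function~$w = \tilde{\chi}(p)\, \eta_S \psi$ satisfies
\[ (i \partial_\tau - H_0)\, w = \tilde{\chi}(p) \Big( \big(H(\tau)-H_0 \big)\, \eta_S - [H(\tau),\eta_S] \Big) \psi = O(S^{-\sigma}) \quad \text{in~$L^2(\R^3)$}\:. \]
On~$Q_S$ we have~$z = Xw + O(S^{-\infty})$ in~$L^2$. Duhamel's formula, \eqref{cross} and the kernel bound for~$X$ yield~$\|\la u \ra^{-1} z\|_{L^2(Q_S)} \lesssim S^{1-\sigma}$. By~\eqref{err} and the Schwarz inequality,
\begin{equation} \label{dyadic}
\int_{Q_S} |z|\,|f|\: dx\, d\tau \lesssim S^{-\sigma} + S^{-\sigma}\, S^{1-\sigma}\, S^{1/2} \lesssim S^{-\varepsilon} \:,\qquad \varepsilon := 2 \sigma - \tfrac{3}{2}>0 \:.
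\end{equation}

{\em{Step 3: Monotonicity.}} We evaluate~$G$ and~$\zeta$ at~$n \cdot x/s$ and set~$I(s) = \int G\, |z|^2\, dx$. Then
\[ \frac{dI}{ds} = \frac{1}{s}\: \Big\la \zeta z,\, \Big( -n_j \sa^j - \frac{n \cdot x}{s} \Big) \zeta z \Big\ra - 2\, \mathrm{Im}\, \la Gz, f \ra \:. \]
On the support of~$\zeta$ we have~$n \cdot x/s \leq 2c$ and~$\sa^j = \alpha^j + O(s^{-\sigma})$. Moreover, $\zeta z = (\chi \pi_+)(p)\, \zeta \psi + O(s^{-\sigma})$ in~$L^2$, and~$\pi_+ \alpha \pi_+ = v\, \pi_+$. By the choice of~$c$, the first term is thus bounded from below by~$-O(s^{-1-\sigma})$. Summing~\eqref{dyadic} over~$S = 2^l s_0$, we obtain
\[ I(s) \geq I(s_0) - O(s_0^{-\varepsilon}) \:. \]
Also, $I(s) = \|G^{1/2} (\chi \pi_+)(p)\, \psi\|^2 + O(s^{-\sigma})$.

We apply this to~$\phi=\phi_j$ and~$t=t_j$. By Definition~\ref{defin}, $I(s_0) = \|\phi_j\|^2 + O(s_0^{-\sigma}) + o(1)$ as~$j \rightarrow \infty$. Thus~$\psi_j = \U(\tau_j,t_j) \phi_j$ satisfies
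\[ \limsup_{j \rightarrow \infty} \Big( \|\psi_j\|^2 - \big\| 1_{\{n \cdot x \geq c s_0\}}\, (\chi \pi_+)(p)\, \psi_j \big\|^2 \Big) \lesssim s_0^{-\varepsilon} \:. \]
As~$s_0$ is arbitrary and~$0 \leq \chi \pi_+ \leq 1$, the sequence~$(\psi_j)$ is incoming with~$\Xi = \supp \chi$.
\end{proof}

The following lemma concerns the exact Kerr-Newman geometry. Its proof is the argument of Enss~\cite{En}.
\begin{Lemma} \label{lemmaenss}
Let~$\psi \in \H^\pm_\infty$ have energies in a compact subset of~$\pm(m,\infty)$. Then, up to terms which tend to zero, the sequence~$\phi_j = \psi(-j)$ is a finite sum of incoming sequences with sign~$\pm$.
\end{Lemma}
\begin{proof}
We take the upper sign. By Theorem~\ref{thmdecomp}, $\phi_j$ tends to zero locally, and~$\phi_j - q(H_0) \phi_j \rightarrow 0$ for some~$q \in C^\infty_0((m,\infty))$. We choose finite partitions of unity in momentum and in the direction of~$x$. Up to terms tending to zero, $\phi_j$ is then a finite sum of sequences~$Y \phi_j$ with~$Y = \theta(x)\, \chi(p)$. Here~$\chi \in C^\infty_0(\R^3 \setminus \{0\})$, the function~$\theta$ is supported in~$\Sigma$ and homogeneous of degree zero for large~$|x|$, and both take values in~$[0,1]$. They are supported in narrow cones around unit vectors~$\hat{\xi}$ and~$\hat{x}$, respectively.

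The commutators of~$\theta$ with compactly supported smooth functions of~$p$ are compact, and~$\phi_j \rightarrow 0$ weakly. Hence~$(Y \phi_j)$ is incoming, with~$n$ parallel to~$\hat{x}-\hat{\xi}$, if~$\hat{x} \cdot \hat{\xi} \leq 0$. Otherwise it is outgoing, with~$n$ parallel to~$\hat{x}+\hat{\xi}$.

In the outgoing case, Lemma~\ref{lemmafar} shows that~$(\jmath_{-j} Y \phi_j)(\tau) \rightarrow 0$ weakly for each fixed~$\tau$. By~\eqref{exhaust}, $\jmath_{-j} Y \phi_j \rightarrow 0$ weakly in~$\H$, so that~$\la Y \phi_j, \phi_j \ra = (\jmath_{-j} Y \phi_j \,|\, \psi) \rightarrow 0$. Since~$Y - Y^* Y$ is non-negative modulo compact operators, it follows that~$Y \phi_j \rightarrow 0$.
\end{proof}

\begin{Prp} \label{prpinf}
For every state without influx in a collapse space-time, $\F^\pm_\infty$ is orthogonal to~$\H^\mp_\infty$.
\end{Prp}
\begin{proof}
Let~$\Psi \in \F^-_\infty$, and let~$\psi \in \H^+_\infty$ be as in Lemma~\ref{lemmaenss}. Such vectors are dense in~$\H^+_\infty$ by Theorem~\ref{thmdecomp}~(iii). Passing to a subsequence in~\eqref{limit}, we can arrange that~$t_j \geq j$ and~$\la \psi(-j), \Psi(-j) - \psi_j(t_j-j) \ra \rightarrow 0$. Then~\eqref{exhaust} and the definition of~$\F^-$ give
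\[ |(\psi|\Psi)| = \lim_{j \rightarrow \infty} \big| \la \psi(-j), \psi_j(t_j-j) \ra \big| \leq \limsup_{j \rightarrow \infty} \big\| C_-^{1/2}\, \U(0,t_j-j)\, \psi(-j) \big\| \:. \]
The right side vanishes by Lemmas~\ref{lemmaenss} and~\ref{lemmafar} and the absence of influx.
\end{proof}

\subsection{Convergence of the States}
\begin{proof}[Proof of Theorem~\ref{thmconv}~(i)]
By Propositions~\ref{prphor} and~\ref{prpinf}, we have~$\F^\pm_\infty \subset \H^\pm$. For~$t>T>0$ we define a contraction~$\iota : \H \rightarrow L^2(\Sigma)$ by~$\iota \psi = \U(0,t-T)\, \psi(-T)$. We write~$o(1)$ for terms which vanish when one takes first the upper limit~$t \rightarrow \infty$ and then~$T \rightarrow \infty$. By~\eqref{exhaust} and~\eqref{Uconv},
\begin{equation} \label{iota}
\la \iota \psi, \iota \psi' \ra = (\psi|\psi') + o(1) \qquad \text{and} \qquad \U(0,t)\, \phi = \iota\, \jmath_0 \phi + o(1) \:.
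\end{equation}
For~$\psi \in \H^\pm$, the compactness property stated after~\eqref{limit} gives
\[ \limsup_{t \rightarrow \infty} \big\| C_\mp^{1/2} \iota \psi \big\| \leq \sup_{\Psi \in \F^\mp_\infty} \big| \la \psi(-T), \Psi(-T) \ra \big| \leq \big\| (1 - \jmath_{-T} \jmath_{-T}^*)\, \psi \big\| \:. \]
Thus~$\mathbf{c}(\iota \psi)$ for~$\psi \in \H^+$, and~$\mathbf{c}^*(\iota \psi)$ for~$\psi \in \H^-$, annihilate the cyclic vector of~$\varrho$ up to~$o(1)$.

Let~$O$ be a product of field operators. In~$\varrho_t(O)$ we replace each argument~$\U(0,t) \phi$ by~$\iota\, C^\Un_+ \jmath_0 \phi + \iota\, C^\Un_- \jmath_0 \phi$, and we anti-commute the approximate annihilation operators to the right. Every non-trivial normally ordered product has expectation~$o(1)$. By~\eqref{iota}, the remaining constant is~$\varrho_\Un(O)+o(1)$. As~$\varrho_t(O)$ does not depend on~$T$, the claim follows for products, and by density for all~$O$.
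\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmconv}~(ii)]
We claim that every~$\xi \in \Cone^+$ over~$\{r>r_0\}$ lies outside the wave front set of~$\{\Theta_t^* \psi : \psi \in \F^-,\, t \geq t_0\}$ for some~$t_0$. This property of~$\xi$ is invariant under time translations and under the bicharacteristic flow in~$\{r>r_0\}$. By~\eqref{scale}, every bicharacteristic of type~(a) has a translate which meets the cone over~$\mathcal{Z}$. For this type the claim thus follows from Lemma~\ref{lemmared}. For the other types we may assume that~$\xi$ lies over~$\M_\ext$ and has~$E>0$.

We choose~$\eta_0 \in C^\infty_0(\Sigma)$ and a smooth function~$\eta_1$ supported in~$\{r>R\}$ such that~$\eta_0+\eta_1=1$ for~$r \geq r_+$. By causality, each~$\psi \in \F^-$ coincides on~$\M_\ext \cap \{\tau \geq 1\}$ with~$\psi^0+\psi^1$, where
\[ \psi^l = \int \theta(s)\: e^{isH} \jmath_0 \big( \eta_l\, \psi(s) \big)\: ds \in \H \:. \]
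Let~$\tilde{\theta} \in C^\infty_0(\R)$ be one on~$\supp \theta$. Fourier inversion gives~$\psi^1 = \int \check{\theta}(H-\omega)\, \jmath_0 w(\omega)\, d\omega$. Here~$\check{\theta}$ is the inverse Fourier transform of~$\tilde{\theta}$, and~$w(\omega) = \int \theta(s)\, e^{i \omega s} \eta_1 \psi(s)\, ds$. The function~$w$ is bounded, and by~\eqref{unif} it decays rapidly as~$\omega \rightarrow +\infty$. Hence~$H^N 1_{(0,\infty)}(H)\, \psi^1$ is bounded uniformly in~$\psi$.

Next, $\psi^0 = k_m f$, where~$f$ is the product of~$\psi$ with a fixed smooth matrix of compact support. The family of these~$f$ has its wave front set in~$\Cone^-$. By Theorem~\ref{thmhad}, the unit ball of~$\H^+$ has its wave front set in~$\Cone^+$. Therefore~$|\bra (i \partial_\tau)^N \phi \,|\, f \ket| \leq c_N \|\phi\|$ for all~$\phi \in \H^+$. This means that~$H^N C^\Un_+ \psi^0$ is uniformly bounded.

All these bounds are preserved by~$e^{-itH}$. We apply Lemma~\ref{lemmaspec} to the translates of~$\psi^1 + C^\Un_+ \psi^0$, and Theorem~\ref{thmhad} to those of~$C^\Un_- \psi^0$. This proves the claim.

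By the anti-commutation relations,
\[ \Theta_t^* \Lambda^- - \Lambda^-_\Un = \Lambda^+_\Un - \Theta_t^* \Lambda^+ \:. \]
We localize this distribution near a pair of points and test it with plane waves of frequencies~$\xi$ and~$\xi'$, where without loss of generality~$|\xi| \geq |\xi'|$. The direction of~$\xi$ stays away from at least one of the cones~$\Cone^\pm$. We use the side of the equation which carries the corresponding sign. The Schwarz inequality, \eqref{Lsup}, Theorem~\ref{thmhad} and the claim (or its analog for~$\F^+$) then give rapid decay in~$\xi$, uniformly for large~$t$. Thus the differences are locally bounded in~$C^\infty$. By part~(i) they tend to zero as distributions, and hence in~$C^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corunique}]
By Theorem~\ref{thmconv}~(i), a stationary Hadamard state without influx agrees with~$\varrho_\Un$ on the algebra over the range of~$\jmath_0$. By stationarity and~\eqref{exhaust} it agrees with~$\varrho_\Un$ everywhere.

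It remains to show that~$\varrho_\Un$ has no influx. Let~$(\phi_j)$ be incoming with sign~$+$, and set~$\psi_j = C^\Un_- \jmath_0 \phi_j$. For any~$T_j>0$,
\[ \|\psi_j\|^2 = \big\la \psi_j(-T_j),\, \jmath_{-T_j}^* \jmath_0\, \phi_j \big\ra \:. \]
By Theorem~\ref{thmdecomp} we can choose~$T_j$ such that, up to an error~$1/j$, the first entry is the sum of a function supported in~$\{r \leq r_++1\}$ and a function in the range of~$\pi_-(p)$. By Lemma~\ref{lemmafar}, the second entry is incoming with sign~$+$. Hence~$\psi_j \rightarrow 0$.
\end{proof}

\section{The Emission Rates} \label{secflux}
In this section we identify~$\H_\ext$ with the Cauchy data on the Boyer-Lindquist surface~$\{t=0\}$. The isometry~$(t,\varphi) \mapsto (-t,-\varphi)$ reverses the sign of the Boyer-Lindquist potential. Combined with charge conjugation, it induces an anti-unitary operator~$\mathcal{I}$ on~$\H_\ext$ which commutes with~$H$, $J$ and real functions of~$r$. The projection~$P' = \mathcal{I} P \mathcal{I}^{-1}$ describes the waves which fall into the black hole.

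By~\eqref{boost}, the ranges of~$P$ and~$P'$ lie in the absolutely continuous subspace of~$H$. We write this subspace as a direct integral over the spectral values~$\omega$ of~$H$ and~$k$ of~$J$, and we define the {\em{total transmission probability}} as the trace in the fiber
\[ \Gamma_k(\omega) = \tr_{\omega,k} \big( P\,(1-P')\,P \big) \:. \]
It is the sum, over an orthonormal basis of modes from the horizon, of the probabilities to escape to infinity. By Theorem~\ref{thmdecomp}~(iii) it vanishes for~$|\omega|<m$. The operator~$\B = P-P'$ satisfies~$\B^2 = P(1-P')P + (1-P) P' (1-P)$. The symmetry~$\mathcal{I}$ shows that both summands have the same trace in almost every fiber, so that
\begin{equation} \label{Bsq}
\tr_{\omega,k} \B^2 = 2\, \Gamma_k(\omega) \:.
\end{equation}

For~$Z=e$, $H$ or~$J$, the conserved current~$\mathrm{Re}\, \Sl \psi | \gamma^j Z \psi \Sr$ describes charge, energy or angular momentum. Its expectation value in a Hadamard state is defined by point splitting. We only use that the subtracted parametrix respects the symmetry~$\mathcal{I}$, as does the usual one constructed locally from~$g$ and~$A$.

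\begin{Thm} \label{thmflux}
In the Unruh state, the renormalized outward fluxes of charge, energy and angular momentum through any sphere~$r=\mathrm{const}>r_+$, per unit of time~$t$, are given by~\eqref{page}. The sum and the integral converge absolutely.
\end{Thm}
The use of the reflection symmetry goes back to~\cite{FT}. The trace computation below is familiar from the Landauer-B\"uttiker formula~\cite{AJPP}; the analogy with Hawking radiation is discussed in~\cite{NBN}.
\begin{proof}
We denote the flux by~$\mathcal{J}(r)$. The reflected state has the density operator~$C' = \mathcal{I} C_\ext \mathcal{I}^{-1}$. It is Hadamard on~$\M_\ext$ and has the flux~$-\mathcal{J}(r)$. By~\eqref{Cext},
\[ C_\ext - C' = \mathsf{n}\, \B \qquad \text{with} \qquad \mathsf{n} = f_\kappa(K) - 1_{(-\infty,0)}(H) \:. \]
This operator is also equal to~$(1-C')-(1-C_\ext)$. Every solution in its range thus has its wave front set in~$\Cone^- \cap \Cone^+ = \emptyset$. By the closed graph theorem, $\mathsf{n} \B$ maps~$\H_\ext$ continuously to~$C^\infty(\M_\ext)$.

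Now let~$\eta(r)$ be any smooth function which vanishes near~$r_+$ and is one for large~$r$. The operator~$i[H,\eta]$ is multiplication by a compactly supported matrix. Its expectation value is the outward probability flux averaged with the weight~$\eta'(r)$. Hence~$S = i[H,\eta]\, Z\, \mathsf{n} \B$ is of trace class. Integrating its smooth kernel over the diagonal gives
\begin{equation} \label{trS}
2 \int \eta'(r)\, \mathcal{J}(r)\: dr = \mathrm{Re}\, \tr S \:.
\end{equation}

By Theorem~\ref{thmdecomp}~(ii) and~\eqref{exhaust}, we have~$\la \psi(\tau), \eta \psi(\tau) \ra \rightarrow \|(1-P) \psi\|^2$ as~$\tau \rightarrow -\infty$. The same limit is obtained on the surfaces of constant~$t$. Indeed, by the divergence theorem the two expressions differ by at most a constant times the integral of~$|\psi|^2$ over a time translate of a fixed compact subset of~$\M_\ext$, and this integral tends to zero. Thus~$e^{itH} \eta\, e^{-itH}$ converges weakly to~$1-P$ as~$t \rightarrow -\infty$, and by symmetry to~$1-P'$ as~$t \rightarrow +\infty$. Consequently,
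\begin{equation} \label{Bint}
\int_{-\infty}^\infty e^{itH}\, i[H,\eta]\, e^{-itH}\: dt = \B \qquad \text{weakly}\:.
\end{equation}

As~$S$ vanishes on the singular subspace of~$H$, we may compress it to the absolutely continuous subspace without changing its trace. We write the compression as~$\sum_l u_l\, (v_l|.)$ with~$\sum_l \|u_l\| \|v_l\|<\infty$, and we set~$S(\omega) = \sum_l u_l(\omega) \la v_l(\omega), . \ra$. The trace norm of~$S(\omega)$ is integrable, and~$\tr S = \int \tr S(\omega)\, d\omega$. Let~$\phi, \phi'$ be eigenvectors of~$J$ which are bounded and compactly supported as functions of~$\omega$. Plancherel's theorem gives
\[ \int_{-\infty}^\infty \big(\phi \,\big|\, e^{itH} S\, e^{-itH} \phi' \big)\: dt = 2 \pi \int \la \phi(\omega), S(\omega)\, \phi'(\omega) \ra\: d\omega \:. \]
By~\eqref{Bint}, the left side equals~$(\phi | Z \mathsf{n} \B^2 \phi')$. Hence~$2 \pi S(\omega)$ is the fiber of~$Z \mathsf{n} \B^2$. Using~\eqref{Bsq}, \eqref{trS} and the fact that~$\eta$ is arbitrary, we obtain
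\[ \mathcal{J}(r) = \frac{1}{2 \pi} \sum_k \int z\, \Big( f_\kappa(\omega - \Omega k - e \Phi) - 1_{(-\infty,0)}(\omega) \Big)\, \Gamma_k(\omega)\: d\omega \]
with absolute convergence. Since~$f_\kappa(y)-1 = -f_\kappa(-y)$, this is~\eqref{page}.
\end{proof}
In the setting of Theorem~\ref{thmconv}~(ii), the fluxes in the state~$\varrho$ converge to these values as~$t \rightarrow \infty$.

\section{Consequences for the Generalized Fermionic Projector States} \label{secFP}
We first note that regularity at the horizon alone forces the Hawking distribution.
\begin{Prp} \label{prpforced}
Let~$C_\pm$ be density operators on~$\H_\ext$ which commute with~$H$. Assume that, for some~$r_0<r_+$, their two-point distributions agree on~$\M_\ext \cap \{\tau>0\}$ with those of a Hadamard state in the region~$\{\tau>0,\, r>r_0\}$. Then~$P\, C_- P = f_\kappa(K)\, P$.
\end{Prp}
\begin{proof}
Let~$\F^\pm$ be the families of the Hadamard state. For~$\phi = k_m f$ with~$f \in C^\infty_0(\M_\ext)$, stationarity and~\eqref{Lsup} give
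\[ (\phi | C_\pm \phi)^{1/2} = \lim_{t \rightarrow \infty}\, \sup_{\psi \in \F^\pm} |\bra f | \Theta_t^* \psi \ket| \leq \sup_{\Psi \in \F^\pm_\infty} |(\phi|\Psi)| \:. \]
The resulting inequality extends to all~$\phi \in \H_\ext$. For~$\phi \in \ran P$, Proposition~\ref{prphor} yields~$(\phi | C_\pm \phi) \leq \|C^\Un_\pm \phi\|^2$. Summed over the two signs, both sides give~$\|\phi\|^2$. Hence equality holds, and the claim follows from~\eqref{Cext}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corFP}]
In the Schwarzschild geometry we have~$K=H$. By~\cite[Theorem~4.1]{FR}, the operator~$\Sig_m$ commutes with~$H$ and vanishes on~$1_{(-m,m)}(H) \H_\ext$. On this subspace~$W(\Sig_m)$ is the constant~$W(0)$. By Theorem~\ref{thmdecomp}~(iii) the subspace lies in the range of~$P$, and by~\eqref{boost} the spectrum of~$H$ on it is~$[-m,m]$. If there were a Hadamard extension to a region~$\{r>r_0\}$, Proposition~\ref{prpforced} would give~$f_\kappa(\omega) = W(0)$ for all~$|\omega|<m$, which is false.
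\end{proof}

These results locate the constructions of~\cite{FR} in the physical picture. The fermionic projector state agrees with the final state of the collapse on the waves which come from infinity. It differs from it on the waves which come from the horizon, and no choice of~$W$ can repair this. The kernel of~$\Sig_m$, which consists of the waves that cannot escape, is populated at the Hawking temperature~$\kappa/2\pi$. With rotation, the corresponding waves are populated according to~$f_\kappa(\omega-\Omega k-e\Phi)$. This is the Fermi sea predicted in~\cite{HaSS}, and Theorem~\ref{thmconv} shows that it forms dynamically. Finally, by~\eqref{Bint} the operator~$\B$ measures the total probability flux, as does the fermionic flux operator of~\cite[Section~5]{FR}. Its square gives the greybody factors in the emission rates.

Several problems remain open. We have not treated extreme black holes or the back-reaction of the radiation on the geometry. Moreover, in a general collapse space-time we proved the convergence of the states, but not that of the renormalized energy-momentum tensor. For the latter one would need an analog of Lemma~\ref{lemmared} at the trapped set and at infinity.

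\end{document}
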